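# Weak-Field Lifetimes and Size Extrapolation for an Anisotropic Heisenberg Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Metastable lifetimes of the classical easy-axis Heisenberg ferromagnet have been estimated with the Projected Dynamics method and extrapolated numerically from small to larger lattices. Here we determine their exponential order analytically, at weak field $H_z$ and at temperatures with $T\ln(1/T)\ll|H_z|$, for every easy-axis exchange anisotropy. The nucleation barrier is $\Xi/|H_z|$ to leading order, where $\Xi$ is given by a Wulff construction. For $J_x=J_y=1$, $J_z=2$ we prove $29.5<\Xi<30.9$, below the Ising value 32. Starting from the metastable ensemble, the time to reach zero magnetization on an $L\times L$ lattice is $L^{-2}\exp(\Xi/T|H_z|)$ to leading exponential order. This law holds up to $L=\exp(\Xi/3T|H_z|)$ and fails beyond that size.

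## 1. Introduction

An ordered ferromagnet does not follow a weak reversal of the applied field at once. It keeps its old magnetization until a fluctuation produces a droplet of the stable phase that is large enough to grow. The mean time $\langle\tau\rangle$ needed to reach zero magnetization increases so quickly with decreasing field and temperature that direct simulation soon becomes impossible.

Droplet theory distinguishes several regimes [1]. In the single-droplet (SD) regime one droplet reverses the whole system, and $\langle\tau\rangle$ is inversely proportional to the volume. In the multi-droplet (MD) regime many droplets take part, and in two dimensions the exponent of the lifetime is expected to drop by a factor of three. The crossover between these regimes is called the dynamic spinodal.

The Projected Dynamics (PD) method [2] computes $\langle\tau\rangle$ from a random walk in the magnetization. Mitchell, Novotny and Muñoz [3] extended it to the anisotropic Heisenberg model. For one set of couplings they found numerical evidence for the droplet regimes, and they extrapolated from $L=16$ to $L=32$ while keeping the cut-off of the smaller system. The PD lifetime is known to be exact when its input probabilities are exact [4,5], and rejection-free algorithms speed up the sampling [6]. Nucleation barriers in Heisenberg particles have also been estimated from wall energies and simulations [7]. These methods do not establish how the lifetime depends on field and size.

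Such laws have been proved for the Ising model, both at low temperature [8,9,10] and at weak field [11,12,13]. There, droplet growth is controlled with a monotone coupling, and we know of no such coupling for Heisenberg spins. Other methods give the time to nucleate a droplet in a large volume, but not the time for it to fill the system [14,15]. For continuous lattice spins, the closest result we know is a surface-order bound, without a sharp constant, on the zero-field spectral gap of the $\varphi^4$ model [16].

In this paper we prove the SD law for the Heisenberg model, including the growth stage, and we locate the size at which it breaks down. The local energy minima of this model are not known explicitly. We therefore show directly that every supercritical configuration can lower its energy across a negligible barrier. Reversibility then converts this into a growth time essentially linear in $L$.

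Section 2 defines the model and states the result. Section 3 treats domain walls and bounds $\Xi$, and Sec. 4 treats energy barriers. Section 5 derives the lifetime, Sec. 6 applies it to size extrapolation, and Sec. 7 summarizes what is proved and what remains open.

## 2. Model

Unit vectors $s_i$ occupy an $L\times L$ periodic square lattice. The couplings satisfy $0\le J_x,J_y<J_z$, and the field is $H_z=-h<0$. Write
$$z_i=s_{iz},\qquad r_i=\sqrt{1-z_i^2},\qquad u_i=(1-z_i)/2 .$$
Up to a constant, the Hamiltonian of Ref. [3] is
$$\mathcal H=E-2hV,\qquad E=\sum_{\langle ij\rangle}e(s_i,s_j),\qquad V=\sum_i u_i, \tag{2.1}$$
where $e(s,s')=J_z(1-zz')-J_xs_xs'_x-J_ys_ys'_y$. We call $V$ the volume of the stable phase.

An update picks a random site, proposes a uniformly distributed orientation, and accepts it with probability $(1+e^{\beta\Delta\mathcal H})^{-1}$, where $\beta=1/T$. The escape time $\tau$ is the first time at which $V\ge L^2/2$, that is, $M_z\le0$. We let each site attempt updates at the times of a rate-one Poisson process. This gives the same mean $\langle\tau\rangle$ as counting Monte Carlo steps per spin. The dynamic is reversible for $\mu(ds)\propto e^{-\beta\mathcal H}ds$, where $ds$ is the product of uniform probability measures.

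To define the wall energy, shrink the lattice spacing to $h$, allowing any translate of the lattice, and regard $u$ as a step function on the plane. We write $s_h\to A$ in $\Omega$ if $u$ converges in $L^1(\Omega)$ to the indicator of the set $A$ as $h\to0$. Let $E(s;\Omega)$ be the energy of the bonds with midpoint in $\Omega$. For a unit vector $\nu$, let $Q_\nu$ be the centered unit square with a side normal to $\nu$. Set
$$\sigma(\nu)=\inf\Big\{\liminf_{h\to0}hE(s_h;Q_\nu):\ s_h\to\{x\cdot\nu<0\}\text{ in }Q_\nu\Big\}, \tag{2.2}$$
where all sequences $h\to0$ are allowed. The Wulff shape and the barrier constant are
$$W=\{x:\ x\cdot\nu\le\sigma(\nu)\text{ for all }\nu\},\qquad \Xi=|W|/2 . \tag{2.3}$$

We consider two initial states. The first is the saturated state of Ref. [3], $s_i=\hat z$ for all $i$, with lifetime $\langle\tau\rangle_\uparrow$. The second is a metastable ensemble in the sense of Penrose and Lebowitz [17].

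To define it, fix $a>4\sigma_{\max}$, where $\sigma_{\max}=\max\sigma$. The *window* at site $x$ is the square of side $m=\lfloor a/h\rfloor$ centered at $x$, and $V_x$ is the sum of $u_i$ over it. The critical volume is $n_c=\Xi/2h^2$, which is below $m^2/4$ for small $h$. A window is

- *quiet* if $V_x\le n_c$,
- *full* if $V_x>3m^2/4$,
- *mixed* otherwise.

Let $\mathcal R$ be the set of configurations in which every window is quiet. The metastable ensemble $\pi$ is $\mu$ conditioned on $\mathcal R$, and its lifetime is $\langle\tau\rangle_\pi$. The constraint applies only at time zero.

**Theorem.** *Put $N=1/(Th)$ and let $\varepsilon>0$. For every sufficiently large $a$ there are $\rho,c>0$ such that the following holds whenever $h\le c$, $T\le c$, $T\ln\beta\le ch$ and $L\ge\rho/h$.*

*(a) With no upper restriction on $L$,*
$$e^{-\varepsilon N}\max\Big\{\frac{e^{\Xi N}}{L^2},\,e^{\Xi N/3}\Big\}\ \le\ \langle\tau\rangle_\pi\ \le\ e^{\varepsilon N}\Big(\frac{e^{\Xi N}}{L^2}+L\ln L\Big). \tag{2.4}$$

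*(b) If also $L^2\ln\beta\le cN$, then*
$$e^{(\Xi-\varepsilon)N}\le\langle\tau\rangle_\uparrow\le e^{(\Xi+\varepsilon)N}. \tag{2.5}$$

Part (b) includes the limit $T\to0$ at any fixed weak field and any fixed $L\ge\rho/h$.

Below, $C$ denotes constants that depend only on the couplings. The symbol $o(N)$ refers to the limit $c\to0$ at fixed $a$ and $\rho$, uniformly in $L$. We repeatedly use
$$\beta=o(N),\qquad h^{-2}\ln\beta=o(N). \tag{2.6}$$
It suffices to treat small $\varepsilon$ and to prove the bounds with a fixed multiple of $\varepsilon$ in place of $\varepsilon$.

## 3. Domain Walls

### 3.1. Continuum limit

Let $J=\max(J_x,J_y)$ and $K=\sqrt{J_z^2-J^2}$. Then $e\ge J_z(1-zz')-Jrr'$. The identity $(1-zz')^2=(rr')^2+(z-z')^2$ and the Cauchy–Schwarz inequality give
$$\alpha(1-zz')-\gamma\,rr'\ge\sqrt{\alpha^2-\gamma^2}\,|z-z'|\qquad(\alpha\ge|\gamma|). \tag{3.1}$$
Since also $1-zz'\ge(r^2+r'^2)/2\ge rr'$, we have
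$$e\ge K|z-z'|,\qquad e\ge\tfrac12(J_z-J)(r^2+r'^2). \tag{3.2}$$

We use standard facts about sets of finite perimeter [18,19]: compactness, the coarea formula, blow-up to a half-plane at almost every boundary point, and approximation by polygons in both area and perimeter. Let $P(A;\Omega)$ be the integral of $\sigma(\nu)$ over the reduced boundary of $A$ in $\Omega$, and write $P(A)=P(A;\mathbb R^2)$.

We also need to glue two configurations. Suppose $h^2\sum|s_i-s'_i|\le\gamma$ in a frame of width $w$ between two concentric squares. The frame contains of order $w/h$ disjoint layers, so on one of them $\sum|s_i-s_i'|\le C\gamma/(wh)$. Use $s'$ inside this layer and $s$ outside. Because $e$ is Lipschitz, the seam adds at most $C\gamma/w$ to $hE$. If $s$ and $s'$ converge to the same set in the frame, this cost tends to zero.

The following lemma is of a familiar type, known for example for two-state spins [20]. Its lower bound uses the blow-up method of Fonseca and Müller [21].

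**Lemma 1.** *The function $\sigma$ extends to a norm with the symmetries of the square lattice. Moreover:*

*(i) If $hE(s_h;\Omega)$ is bounded for an open square $\Omega$, then along a subsequence $s_h\to A$ in $\Omega$, with $P(A;\Omega)\le\liminf hE(s_h;\Omega)$.*

*(ii) For every bounded set $A$ of finite perimeter there are $s_h\to A$ such that the measures $hE(s_h;\cdot)$ converge weakly to $P(A;\cdot)$.*

*Proof.* Fix $\delta>0$. Take a nearly optimal sequence in (2.2) and glue it, in a frame of width $\delta$, to the sharp wall made of spins $\pm\hat z$. This gives a tile with some spacing $h_0\le\delta$. The tile agrees with the sharp wall near its boundary, and $h_0E\le\sigma(\nu)+C\delta$.

Given a polygon, let $h\to0$ and line each edge with lattice translates of the appropriate tile, positioned to within one spacing. Use spins $\pm\hat z$ elsewhere. Each junction of tiles costs energy at most $C$, and each corner costs an amount independent of $h$. Thus $hE$ per unit length of an edge is at most $\sigma(\nu)+C\delta$ in the limit. A diagonal sequence removes $\delta$.

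Applied to a fine zigzag approximating a straight wall, this construction gives the triangle inequality for the homogeneous extension of $\sigma$. Positivity follows from (3.2), and the symmetries follow from the definition. Approximation by polygons now gives $s_h\to A$ with $\limsup hE(s_h)\le P(A)$ for every set in (ii).

For (i), Eq. (3.2) bounds the variation of $u$ and shows that $\int u(1-u)\to0$. Hence a subsequence converges to a set $A$ of finite perimeter. Let $\kappa$ be a weak limit of $hE(s_h;\cdot)$. At almost every boundary point $x$, with normal $\nu$, the sets $(A-x)/t$ tend to a half-plane as $t\to0$. At the same time $\kappa(x+tQ_\nu)/t$ tends to the density of $\kappa$ with respect to boundary length. Choose $t\to0$ so that $\kappa$ gives no mass to the sides of these squares, and let $h/t\to0$ sufficiently fast. The rescaled configurations are admissible in (2.2), so the density is at least $\sigma(\nu)$. This proves (i).

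The same argument gives $\kappa\ge P(A;\cdot)$ for the sequence constructed above. Its total mass is at most $P(A)$, so (ii) follows. ∎

The limit of $h\mathcal H$ is therefore
$$F(A)=P(A)-2|A|.$$
Wulff's inequality [19] states that $P(A)\ge2\sqrt{|W||A|}$, with equality for dilates of $W$. Consequently
$$P(A)\ge4|A|\ \text{ if }|A|\le\Xi/2,\qquad F(A)\ge0\ \text{ if }|A|\le2\Xi,\qquad F(tW)=4\Xi\,t(1-t). \tag{3.3}$$
The critical droplet is $W/2$. It has area $\Xi/2$ and energy $\Xi$.

### 3.2. The barrier constant

**Proposition.** *In general $8K^2\le\Xi\le8J_z^2$, and the upper inequality is strict if $J>0$. For $J=1$ and $J_z=2$,*
$$29.5<\Xi\le64\sqrt3-80<30.9 . \tag{3.4}$$

*Proof.* Take a tile from the proof of Lemma 1 and let $0\le\gamma\le J_z-J$. Add $\gamma(r^2+r'^2)/2$ to each horizontal bond and subtract the same expression from each vertical bond. The total energy is unchanged, since each site has two bonds of each kind and $r=0$ near the boundary.

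A horizontal bond now carries at least $J_z(1-zz')-(J-\gamma)rr'$. A vertical bond carries at least $(J_z-\gamma)(1-zz')-Jrr'$. By (3.1), these are at least $p_1|z-z'|$ and $p_2|z-z'|$, where
$$p_1=\sqrt{J_z^2-(J-\gamma)^2},\qquad p_2=\sqrt{(J_z-\gamma)^2-J^2}.$$
Along every row or column that crosses the wall, $z$ changes by 2. Hence $\sigma(\nu)\ge2p_1|\nu_1|+2p_2|\nu_2|$, so $(2p_1,2p_2)\in W$. The choice $\gamma=0$ gives $|W|\ge16K^2$.

For $J=1$ and $J_z=2$, the choices $\gamma=1,\frac34,\frac12,\frac14,0$ give the points
$$(4,0),\quad\tfrac12(\sqrt{63},3),\quad(\sqrt{15},\sqrt5),\quad\tfrac12(\sqrt{55},\sqrt{33}),\quad(\sqrt{12},\sqrt{12}).$$
With their images under the lattice symmetries, they span a polygon of area $59.17\ldots$. This proves the lower bound in (3.4).

For the upper bounds, the sharp wall gives $\sigma(1,0)\le2J_z$. If $J>0$, place Gochev's one-dimensional wall [22] along the diagonal, as is done for quantum interfaces [23]. That is, take $z_i=\tanh[\eta(i_1+i_2)]$ with $\cosh\eta=J_z/J$, and point all transverse components along the axis with coupling $J$. Substitution gives $e=K|z-z'|$ on every bond, so $\sigma(1,1)\le4K$.

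Thus $W$ lies in the region $|x_1|,|x_2|\le2J_z$, $|x_1|+|x_2|\le4K$. For $J>0$ this region has area less than $16J_z^2$. For $K\ge J_z/2$ its area is $16J_z^2-32(J_z-K)^2$, which gives the upper bound in (3.4). ∎

The value $8J_z^2$ is the weak-field barrier constant of the Ising model with coupling $J_z$ [8]. Any transverse coupling rounds the corners of the critical droplet and lowers the barrier at leading order.

## 4. Energy Barriers

A *path* is a finite sequence of configurations in which one spin changes at each step.

### 4.1. Downhill paths

We first show that nearby configurations are separated by a small barrier. The choice of starting point in the proof is the cycle lemma of Dvoretzky and Motzkin [24].

**Lemma 2.** *Let $s$ and $s'$ differ only in a square of side at most $L/2$, and put $d=\sum_i|s_i-s'_i|$. There is a path from $s$ to $s'$, changing only spins at which they differ, along which*
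$$\mathcal H\le\max\{\mathcal H(s),\mathcal H(s')\}+C(1+\sqrt d).$$

*Proof.* Enlarge the square by one layer and let $\ell=1+\lfloor\sqrt d\rfloor$. From each successive group of $\ell$ horizontal lines between rows, select the line whose adjacent sites have the least $\sum|s_i-s'_i|$. These sums total at most $2d/\ell$, and the selected lines cut the square into strips of height at most $2\ell$. Order the sites strip by strip, and column by column within each strip. Close this order into a cycle.

Assign to each site its field energy and half the energy of its bonds. Let $\Delta_i$ be the change in this quantity from $s$ to $s'$, so that $\sum\Delta_i=\mathcal H(s')-\mathcal H(s)$. Replacing $s$ by $s'$ on a cyclic interval changes $\mathcal H$ by the sum of $\Delta_i$ over the interval, plus an error from the bonds leaving it. All but $C\ell$ of those bonds either cross a selected line or join two unchanged spins. The error is therefore at most $C(\ell+d/\ell)$.

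Let $\bar\Delta$ be the mean of the $\Delta_i$. Start the replacement just after a site at which the partial sum of $\Delta_i-\bar\Delta$ is largest. Then the first $k$ terms sum to at most $k\bar\Delta\le\max\{0,\sum\Delta_i\}$, for every $k$. ∎

Next we show that $F$ has no traps. A *polygonal set* is a bounded set whose boundary consists of finitely many disjoint simple polygonal curves. Let $Q$ be the centered square of side $a$.

**Lemma 3.** *For every small $\delta>0$ there is a radius $R>a$ with the following property. Let $A_0$ be a polygonal set such that $A_0$ and its complement each occupy area at least $\Xi/2-\delta$ in $Q$. Then there are polygonal sets $A_1,\dots,A_n$, equal to $A_0$ outside the centered disk of radius $R$, such that*
$$|A_j\triangle A_{j+1}|\le\delta,\qquad F(A_{j+1})\le F(A_j),\qquad F(A_n)\le F(A_0)-\Xi+4\delta .$$

*Proof.* Call a boundary curve *small* if its diameter is at most $\sqrt\delta$. Put $b=\sigma_{\max}+1$.

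*Step 1.* There is $\eta>0$, depending only on $\delta$ and the couplings, with the following property. If a curve that is not small passes through a point $x$, then $F$ can be lowered by $\eta$ through a change of area less than $\delta$ within distance $2b$ of $x$.

Cover the disk of radius $b$ about $x$ by open squares of side $\sqrt\delta/2$. If the boundary length in the disk is at least a suitable $M(\delta)\ge1$, one square $q$ has $P(A;q)\ge P(q)+1$. Adding $q$ to $A$ then lowers $F$ by at least 1. We may therefore assume that the length is less than $M$. Orient the curves with $A$ on their left.

If the curve through $x$ leaves the disk, take its arc from $x$ to the first exit point $y$. Translate the arc by a vector $\zeta\perp(y-x)$ of length $\delta/M$, and reconnect its ends by two segments. The wall energy rises by at most $2\sigma_{\max}|\zeta|$. For one sign of $\zeta$ the signed area rises by $b|\zeta|$. The wall energy minus twice the signed area thus drops by at least $2\delta/M$.

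If the curve stays in the disk, let $p\ge\sqrt\delta/C$ be its wall energy and $\alpha$ its signed area. Dilating it about $x$ by a factor $1+t$ changes $p-2\alpha$ by $t(p-4\alpha)-2t^2\alpha$. Take $|t|=\delta/(2bM)$, with the sign that makes the first term nonpositive. The change is then at most
$$-\tfrac12t^2\big(|p-4\alpha|+4\alpha\big)\le-\tfrac12t^2p .$$

In both cases the area swept, counted with multiplicity, is less than $\delta$. The moved curve may cross itself or other curves. Let $\varphi$ be the total winding number of the new family of curves, and put $A'=\{\varphi\ge1\}$. By the coarea formula, the wall energy of the family minus $2\int\varphi$ is at least
$$F(A')+\sum_{k\ge2}F(\{\varphi\ge k\}).$$
The sets with $k\ge2$ have area less than $\delta$, so their terms are nonnegative by (3.3). Thus $A'$ achieves the gain computed above. An arbitrarily small perturbation makes its boundary curves simple and disjoint while keeping half of this gain.

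*Step 2.* Put $R_j=a+j(2b+4)$. At stage $j=1,2,\dots$, apply Step 1 at a point of the centered disk of radius $R_j$, if possible. If this succeeds $\lceil\Xi/\eta\rceil$ times, we are done.

Otherwise, at some stage $j$, every curve meeting that disk is small. All sets constructed so far agree outside radius $R_j-4$. Take the union of the closed disk of radius $R_j-2$ with the curves that meet it. The outer boundary of a thin neighborhood of this union is a circuit that surrounds $Q$, meets no curve, and encloses only small curves.

Erase the outermost enclosed curves one at a time, together with their contents. Each erasure changes an area of at most $\delta$ and lowers $F$, by (3.3). In the final set $A_n$, the whole interior of the circuit is in the same phase as the circuit.

Let $G_i$ be the part of this interior that is in the opposite phase in $A_i$. Its area goes from at least $\Xi/2-\delta$ to zero in steps of at most $\delta$. For some $i$, therefore, $\Xi/2-2\delta\le|G_i|\le\Xi/2$. By (3.3),
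$$F(A_0)-F(A_n)\ge F(A_i)-F(A_n)\ge P(G_i)-2|G_i|\ge2|G_i|\ge\Xi-4\delta .$$
In either case all changes lie within a radius independent of $A_0$. ∎

We now return to the lattice.

**Lemma 4.** *Given $\varepsilon$ and $a$, there is $\rho$ such that the following holds for small $h$. Let $B_x$ be the square of side $\rho/(2h)$ about $x$, and let $s$ be any configuration whose window at $x$ is not full. There is a path from $s$, changing only spins in $B_x$, that ends at energy at most $\mathcal H(s)-(\Xi-\varepsilon)/h$. Along this path,*
$$\mathcal H-\mathcal H(s)\le\begin{cases}\varepsilon/h&\text{if the window is mixed in }s,\\ (\Xi+\varepsilon)/h&\text{if it is quiet in }s.\end{cases}$$

*Proof.* Choose $\delta$ with $\sqrt\delta$ much smaller than $\varepsilon$. Take $R$ from Lemma 3 and put $\rho=4R+12$. Suppose that there are counterexamples $s=s_h$ with $h\to0$. We use lattice spacing $h$, with $x$ at the origin.

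Cover the centered square of side $2R+3$ by squares $q$ of side $\sqrt\delta$. If $hE(s;q)>\Xi+C$ for one of them, setting its spins to $-\hat z$ lowers $\mathcal H$ by at least $\Xi/h$. Lemma 2 achieves this with barrier $C\sqrt\delta/h$, so $s$ is not a counterexample. Hence $hE$ is bounded in the large square, and along a subsequence $s_h\to A$.

By the pigeonhole principle, along a further subsequence there is a centered square $\Omega$, of side between $2R+2$ and $2R+3$, whose outer frame of some fixed width $w<1$ carries $hE\le\delta$. Choose a polygonal set $A_0$ with
$$|(A\triangle A_0)\cap\Omega|\le\delta w,\qquad P(A_0;\Omega)\le P(A;\Omega)+\delta .$$

We may assume that the window is of the same type for all $h$. If it is mixed, take the sets $A_j$ of Lemma 3. If it is quiet, take $A_j=A_0\cup t_jW$, where $0=t_0<\dots<t_n=2$ and the area increments are at most $\delta$. Since $2W\subset Q$, we have $|A_0\cap t_jW|\le\Xi/2+\delta$. The inequality $P(A\cup B)+P(A\cap B)\le P(A)+P(B)$ and (3.3) give
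$$F(A_j)-F(A_0)\le F(t_jW)-F(A_0\cap t_jW)\le4\Xi\,t_j(1-t_j).$$
The right side never exceeds $\Xi$, and it ends at $-8\Xi$.

For each $j$, take the configurations of Lemma 1(ii) for $A_j$ and glue them to $s_h$ in the inner half of the frame. Call the result $s^j$. The seam adds at most $C\delta$ to $hE$. Both parts of Lemma 1 then give, for small $h$,
$$h\,[\mathcal H(s^j)-\mathcal H(s_h)]\le F(A_j)-F(A_0)+C\delta .$$
Consecutive members of $s_h,s^0,\dots,s^n$ have $d\le C\delta/h^2$. Lemma 2 joins them with an additional barrier of at most $C\sqrt\delta/h$. This is the required path, a contradiction. ∎

### 4.2. The cost of a critical window

**Lemma 5.** *Given $\varepsilon$, for $a$ large and then $c$ small, we have $\mathcal H\ge0$ on $\mathcal R$ and*
$$\pi(V_x>n_c-1)\le e^{-(\Xi-\varepsilon)N}. \tag{4.1}$$

*Proof.* Fix a small $\delta>0$. Consider first a configuration that equals $\hat z$ outside one window and has $V\le n_c$. We claim that, for small $h$,
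$$E\ge(4-\delta)hV. \tag{4.2}$$
The planar Sobolev inequality $\sum u_i^2\le(\sum_{\langle ij\rangle}|u_i-u_j|)^2$ and (3.2) give $V\le C(E^2+E)$. Any counterexample with small $h$ thus has $h^2V\ge1/C$. By Lemma 1(i), a sequence of counterexamples would have a limit $A$ with $0<|A|\le\Xi/2$ and $P(A)\le(4-\delta)|A|$. This contradicts (3.3).

Now let $s\in\mathcal R$. Let $\Lambda$ be a union of disjoint rectangles, each of which fits in a window. Let $V_\Lambda$ be the volume in $\Lambda$, and $V_\partial$ the volume on the sites adjacent to the sides of the rectangles. Obtain $s^\circ$ from $s$ by setting all spins in $\Lambda$ to $\hat z$. Applying (4.2) to each rectangle, and using $e(\hat z,s_i)=2J_zu_i$, we get
$$\mathcal H(s)-\mathcal H(s^\circ)\ge(2-\delta)hV_\Lambda-CV_\partial . \tag{4.3}$$

Divide the torus into horizontal and vertical bands of widths between $m/4$ and $m/2$. In each band choose the line with the least adjacent volume. These lines cut the torus into admissible rectangles with $V_\partial\le CV/m$. Then (4.3) gives $\mathcal H\ge(2-\delta-C/a)hV\ge0$.

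If $V_x>n_c-1$, make the same construction in the $3m\times3m$ square about $x$, whose volume is at most $9n_c$. The outermost lines bound a rectangle $\Lambda$ containing the window at $x$, and $V_\partial\le Cn_c/m$. Since $2hn_c=\Xi/h$, the right side of (4.3) is at least $(\Xi-\varepsilon/2)/h$ for small $\delta$ and large $a$.

To compare probabilities, replace $u_i$ by $T^2u_i$ in $\Lambda$, keeping the azimuths. For given $\Lambda$ this map is injective and sends $\mathcal R$ into itself. Its Jacobian is at least $T^{18m^2}$, because $u_i$ is uniformly distributed under $ds$. The new spins lie within $2T$ of $\hat z$, so the new energy is within $CTm^2$ of $\mathcal H(s^\circ)$. There are at most $Cm^4$ choices of $\Lambda$. The probability in (4.1) is therefore at most
$$\exp\big[-(\Xi-\varepsilon/2)N+Cm^2\ln\beta\big],$$
and (2.6) completes the proof. ∎

## 5. Metastable Lifetime

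### 5.1. Lower bound

This part follows Schonmann's argument for the Ising model [11]. Run a second process with the same initial state and the same random numbers, but reject every move out of $\mathcal R$. This restricted process is stationary under $\pi$ and always has $V\le L^2/4$.

Call each such rejection a *seed*. A move changes any $V_x$ by at most one. By Lemma 5, the mean number of seeds per site and unit time is therefore at most
$$I=m^2e^{-(\Xi-\varepsilon)N}.$$
The two processes agree until the first seed, so
$$\mathrm{Prob}_\pi(\tau\le t)\le L^2It . \tag{5.1}$$
Hence $\langle\tau\rangle_\pi\ge1/(4L^2I)$.

A disagreement between the processes can spread from a seed only along a self-avoiding chain of neighboring sites updated at increasing times. Let $t\ge1$ and $n=\lceil30t\rceil$. The probability that a chain of $n$ updates reaches a given site by time $t$ is at most $(4t)^n/n!\le e^{-30}$. A given site has thus disagreed by time $t$ with probability at most $CIt^3+e^{-30}$.

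Escape requires disagreement at $L^2/4$ sites or more. By Markov's inequality,
$$\mathrm{Prob}_\pi(\tau\le t)\le4(CIt^3+e^{-30}).$$
Hence $\langle\tau\rangle_\pi\ge I^{-1/3}/C$, which completes the lower bound in (2.4).

### 5.2. From paths to relaxation rates

Let $s^{i\omega}$ be $s$ with spin $i$ replaced by $\omega$, and let $w(s,s^{i\omega})$ be the acceptance probability. Note that $w\ge e^{-C\beta}=e^{-o(N)}$. The Dirichlet form of the dynamic is
$$\mathcal D(f)=\frac12\sum_i\int\mu(ds)\int d\omega\;w(s,s^{i\omega})\,[f(s^{i\omega})-f(s)]^2 .$$
Let $\mathcal D_x$ be the same sum restricted to $i\in B_x$. The next lemma is a local version of the path method of Holley and Stroock [25].

**Lemma 6.** *For suitable $\rho$, small $c$ and every bounded $f$,*
$$\int_{x\ \rm mixed}f^2d\mu\le e^{\varepsilon N}\mathcal D_x(f)+e^{-(\Xi-\varepsilon)N}\int f^2d\mu, \tag{5.2}$$
$$\int_{x\ \rm quiet}f^2d\mu\le e^{(\Xi+\varepsilon)N}\mathcal D_x(f)+e^{-(\Xi-\varepsilon)N}\int f^2d\mu . \tag{5.3}$$

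*Proof.* Use Lemma 4 with $\varepsilon/2$. It suffices to prove the inequalities with the spins outside $B_x$ fixed and with $\mu=e^{-\beta\mathcal H}ds$. Write $\lesssim$ for inequality up to a factor $e^{o(N)}$.

Divide the sphere into at most $C\beta^3$ pieces of equal area and diameter at most $T$. A *cell* $\xi$ is a choice of one piece for each spin in $B_x$. By (2.6) there are $e^{o(N)}$ cells, and $\beta\mathcal H$ varies by $o(N)$ within each. Let $\mathcal H_\xi$ be a value of the energy in $\xi$, and let $f_\xi$ be the uniform average of $f$ over $\xi$.

Under a product measure, the variance is at most the sum of the mean single-variable variances. This gives
$$\int_\xi f^2d\mu\lesssim\mathcal D_x(f)+e^{-\beta\mathcal H_\xi}f_\xi^2 .$$
For cells $\xi,\xi'$ that differ at one site, Jensen's inequality gives
$$(f_\xi-f_{\xi'})^2\lesssim e^{\beta\mathcal H_\xi}\mathcal D_x(f).$$
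It also gives $f_\xi^2\lesssim e^{\beta\mathcal H_\xi}\int f^2d\mu$ for every cell.

Suppose that $\xi$ contains a configuration of the type considered. Follow its path from Lemma 4, whose barrier we call $\Gamma/h$, and erase the loops from the resulting sequence of cells. At most $e^{o(N)}$ steps remain. Apply the second bound to each step and the third to the last cell. By the Cauchy–Schwarz inequality,
$$\int_\xi f^2d\mu\lesssim e^{\Gamma N}\mathcal D_x(f)+e^{-(\Xi-\varepsilon/2)N}\int f^2d\mu .$$
Summing over $\xi$ proves the lemma. ∎

Let $k_q$, $k_m$ and $k_f$ be the numbers of quiet, mixed and full windows, and put $k=k_m+k_f$. Before escape the system lies in $U=\{V<L^2/2\}$. Since $\sum_xV_x=m^2V$, on $U$ we have $k_f\le2L^2/3$, and so $k_q+k_m\ge L^2/3$.

Shifting a window by one site changes its volume by at most $m$. A neighbor of a full window is therefore never quiet. The isoperimetric inequality on the torus now gives $k_m\ge\sqrt{k_f}/C$, and hence $k_m\ge\sqrt k/C$ on $U$.

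Let $f$ vanish outside $U$. Add (5.2) and (5.3), sum over $x$, and absorb the last terms into the left side. This gives
$$\int f^2d\mu\le L^{-2}e^{(\Xi+3\varepsilon)N}\,\mathcal D(f). \tag{5.4}$$
Now sum (5.2) alone, and bound its last term by (5.4). The factors $L^2$ and $e^{\Xi N}$ cancel, leaving
$$\int\sqrt k\,f^2d\mu\le e^{5\varepsilon N}\,\mathcal D(f). \tag{5.5}$$
Inequality (5.4) controls nucleation, and (5.5) controls growth.

### 5.3. Upper bound

We bound the residence time in each dyadic range of $k$. The decomposition resembles the spectral-profile method [26], and the logarithmic test function goes back to Moser [27].

Normalize $\mu(\mathcal R)=1$. Put $S_{-1}=\mathcal R$ and $S_j=\{k\le2^j\}$ for $0\le j\le\lceil2\log_2L\rceil$. We first show that
$$\ln\mu(S_j)\le2^je^{\varepsilon N}\ln L . \tag{5.6}$$
The set of windows that are not quiet can be chosen in at most $(L^2+1)^{2^j}$ ways. Given this set, multiply $u_i$ by $n_c/m^2$ at the at most $2^jm^2$ sites that it covers. This is an injective map into $\mathcal R$. Each site contributes a factor $n_c/m^2$ to the Jacobian and at most $C$ to the energy change. Since $\beta m^2=e^{o(N)}$, (5.6) follows.

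Let $\psi(s)$ be the mean time spent in $\mathcal R$ before escape, starting from $s$. It vanishes outside $U$. It is bounded, because the probability of escape within unit time has a positive lower bound independent of $s$.

By reversibility, $\psi\,d\mu$ is the mean residence measure of an escape started from $\pi$. In particular $\langle\tau\rangle_\pi=\int\psi\,d\mu$. The backward equation for $\psi$ reads $\mathcal D(\psi,\phi)=\int\phi\,d\pi$ for every bounded $\phi$ vanishing outside $U$, where $\mathcal D(\cdot,\cdot)$ is the bilinear form of $\mathcal D$.

For $0<\theta\le1$, take
$$\phi=\ln(1+\psi/\theta),\qquad f_\theta=\sqrt{\psi+\theta}-\sqrt\theta .$$
The inequality $(x-y)\ln(x/y)\ge4(\sqrt x-\sqrt y)^2$ and Jensen's inequality give
$$4\mathcal D(f_\theta)\le\int\ln(1+\psi/\theta)\,d\pi\le\ln(1+\langle\tau\rangle_\pi)+\ln(1/\theta). \tag{5.7}$$
Moreover, $f_\theta$ vanishes outside $U$, and $\psi\le\theta+2f_\theta^2$.

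With $\theta=1$, Eqs. (5.4) and (5.7) bound the time spent in the metastable well:
$$\int_{\mathcal R}\psi\,d\mu\le1+L^{-2}e^{(\Xi+3\varepsilon)N}\ln(1+\langle\tau\rangle_\pi).$$
On $S_j\setminus S_{j-1}$ we have $k\ge2^{j-1}$. With $\theta=1/\mu(S_j)$, Eqs. (5.5)–(5.7) give
$$\int_{S_j\setminus S_{j-1}}\psi\,d\mu\le1+2^{-j/2}e^{5\varepsilon N}\Big[\ln(1+\langle\tau\rangle_\pi)+2^je^{\varepsilon N}\ln L\Big].$$
Adding these bounds, we find
$$\langle\tau\rangle_\pi\le Y\ln(1+\langle\tau\rangle_\pi)+e^{7\varepsilon N}L\ln L,\qquad Y=L^{-2}e^{(\Xi+3\varepsilon)N}+e^{6\varepsilon N}.$$
Finally, $\ln(1+x)\le\ln(2Y)+(1+x)/(2Y)$, so
$$\langle\tau\rangle_\pi\le1+2Y\ln(2Y)+2e^{7\varepsilon N}L\ln L .$$
Since $\ln(2Y)\le CN$, part (a) of the Theorem is proved. ∎

### 5.4. The saturated initial state

Assume $L^2\ln\beta\le cN$. Let $X$ be the set of configurations with all $u_i\le T^2$. For small $T$ we have $X\subset\mathcal R$.

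With probability at least $e^{-L^2}$, the first $L^2$ updates visit every site once. A proposed move within $X$ changes $\mathcal H$ by at most $CT$, so it is accepted with probability at least $1/C$. After these updates, the law of the surviving process therefore dominates $(T^2/C)^{L^2}$ times the uniform distribution on $X$.

By Lemma 5, $\int_{\mathcal R}e^{-\beta\mathcal H}ds\le1$. The uniform distribution on $X$ thus has density at most $(C/T^2)^{L^2}$ relative to $\pi$. Combining these facts with (5.1) gives
$$\langle\tau\rangle_\uparrow\ge\frac{(T^2/C)^{2L^2}}{4L^2I}\ge e^{(\Xi-2\varepsilon)N}.$$

For the upper bound, start from any configuration in $U$. By the time $t_1=e^{C\beta}\ln(4L^2)$, every spin has accepted a move with probability at least $3/4$. On that event the configuration consists of one proposal from each site. The mean number of such combinations of proposals lying in any given set is $t_1^{L^2}$ times its $ds$-measure. The hypotheses imply $L^2\le\beta^2$. On this event, the law at time $t_1$ therefore has density at most $e^{C\beta L^2}$ relative to the normalized Gibbs measure.

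By (5.4), the $L^2(\mu)$ norm of the surviving density decays at rate at least $L^2e^{-(\Xi+3\varepsilon)N}$. Escape thus occurs by time $t_1+C\beta e^{(\Xi+3\varepsilon)N}$ with probability at least $1/2$, from every starting point. By the Markov property, the mean escape time is at most twice this time. This proves part (b). ∎

## 6. Size Extrapolation

The PD method of Ref. [3] uses the bins $n=\lfloor V\rfloor$ and the growth and shrinkage rates $g(n)$ and $s(n)$, averaged over escapes from the saturated state. Take $L$ even, and let $t(n)$ be the mean residence time in bin $n$, with $t(L^2/2)=0$. Each escape crosses each bin boundary below the cut-off once more upward than downward. Therefore
$$g(n)t(n)-s(n+1)t(n+1)=1 .$$
This is the PD recursion, so with exact rates the PD lifetime $\tau_{\rm PD}=\sum_n t(n)$ equals $\langle\tau\rangle_\uparrow$. This identity is due to Refs. [4,5]. Combined with the Theorem, it shows how far the result for one small system can be carried.

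Let $L_0$ be the smallest even integer above $\rho/h$, and define
$$\tau_{\rm ex}(L)=(L_0/L)^2\,\tau_{\rm PD}(L_0).$$

**Corollary.** *Under the hypotheses of the Theorem, with $c$ decreased if necessary, let $L=e^{\lambda N}\ge L_0$. Then*
$$\Big|\frac1N\ln\frac{\langle\tau\rangle_\pi}{\tau_{\rm ex}(L)}\Big|\le3\varepsilon\qquad\text{if }\lambda\le\Xi/3,$$
$$\frac1N\ln\frac{\langle\tau\rangle_\pi}{\tau_{\rm ex}(L)}\ge2\Big(\lambda-\frac\Xi3\Big)-3\varepsilon\qquad\text{if }\lambda>\Xi/3 .$$

*Proof.* By (2.6), part (b) applies to $L_0$, and $\ln L_0=o(N)$. Thus $N^{-1}\ln\tau_{\rm ex}$ is within $\varepsilon+o(1)$ of $\Xi-2\lambda$. If $\lambda\le\Xi/3$, then $L\le e^{\Xi N}/L^2$, and both sides of (2.4) have this exponent to within $\varepsilon+o(1)$. If $\lambda>\Xi/3$, use the second lower bound in (2.4). ∎

To exponential accuracy, extrapolation by the inverse volume is therefore valid precisely up to the dynamic spinodal
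$$|H_z|\simeq\frac{\Xi}{3T\ln L}.$$
The extrapolation in Ref. [3] kept the stopping bin of the small system. The Corollary concerns the true cut-off $M_z=0$ of the large system, which may be exponentially larger than the small one.

## 7. Summary

We have proved the single-droplet law for the Heisenberg model at weak field and low temperature, for any easy-axis exchange anisotropy. The barrier constant is half the area of the Wulff shape. For the couplings of Ref. [3] it lies between 29.5 and 30.9, so an Ising approximation overestimates the lifetime by an exponentially large factor. The PD lifetime of a system comparable in size to the critical droplet fixes the exponent for all sizes up to the dynamic spinodal, and inverse-volume extrapolation fails beyond it. The proof uses no monotonicity, and it applies unchanged to Metropolis acceptance.

The results are asymptotic. They do not give prefactors, and they make no quantitative prediction at the temperature $T=1$ simulated in Ref. [3]. In exponentially large systems we start from the metastable ensemble; the saturated start is covered only when $L^2\ln\beta\ll N$.

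In the MD regime we have proved the lower bound with exponent $\Xi/3$, but not a matching upper bound. That bound would require control of many droplets growing at the same time, and it remains open.
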